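# The spin diffusion constant of the easy-axis XXZ chain vanishes in the weak dephasing limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spin-½ XXZ chain with anisotropy $|\Delta|>1$ at infinite temperature, subject to dephasing noise of strength $\gamma\le1$. We prove that its Green–Kubo spin diffusion constant is at most $C|\Delta|^{-1}(\log(|\Delta|/\gamma))^{-1/2}$. The noiseless chain is at least diffusive, so the diffusion constant is discontinuous at the integrable point. This proves the discontinuity predicted by De Nardis, Gopalakrishnan, Vasseur and Ware, and disproves their prediction of a positive weak-noise limit. The proof uses the $U_q(\mathfrak{sl}_2)$ symmetry to build almost conserved operators that count upcrossings of the height function.

## 1 Introduction

This paper concerns the effect of weak noise on spin transport in an integrable chain. A ballistic transport coefficient is expected to become finite, and large, when integrability is weakly broken. The situation is less clear when the integrable system is already diffusive. The basic example is the XXZ chain with $|\Delta|>1$ at zero magnetization, for which generalized hydrodynamics predicts a finite, positive diffusion constant [4, 7].

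De Nardis, Gopalakrishnan, Vasseur and Ware [5] studied this chain with dephasing. From a kinetic argument and simulations they predicted that the diffusion constant jumps as soon as $\gamma>0$, to a positive value that is independent of $\gamma$ and of order $1/\Delta$ for large $\Delta$. For other perturbations the numerical evidence is divided: a discontinuity is reported in [13], and continuity in [9].

The rigorous results closest to ours concern $\gamma=0$. Lower bounds come from quadratically extensive charges [14, 11, 6]. Takasan [15] recently showed that the second moment of the spin correlation function lies between $ct$ and $Ct\log^2t$. To our knowledge, the discontinuity has not been proved for any finite $\Delta$.

We prove it for every $|\Delta|>1$, and we show that the weak-noise limit is zero. Informally, the mechanism is as follows. View a spin configuration as a random walk path. The Hamiltonian moves the deep valleys and high peaks of the path sideways, but hardly changes their heights. The density of upcrossings of intervals of a large length $J$ therefore measures how much the path has been stretched. All scales $J$ measure the same stretching, while the noise acts almost orthogonally on different scales. Averaging over logarithmically many scales produces a density that the noise barely affects.

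Several ingredients come from earlier work:

- The treatment of the Green–Kubo formula by parity and by an approximate Poisson equation is adapted from noisy oscillator chains [1, 2].
- The bilinear expressions of Section 5 are lattice versions of the $T\bar T$ operator [16]. Takasan [15] uses a decomposition of the current of this type, with a single transfer-matrix charge.
- The quantum group symmetry is that of [12]. The relation between highest weights and minima of paths is classical [3], and is used in [8] to study frozen domain walls in the XXZ chain.
- Conserved quantities read from the excursions of a path are familiar in the box-ball system [10].

The new steps are the construction of the upcrossing operators, the comparison of their currents across scales, and the estimate of their Dirichlet form.

### 1.1 Organization of the paper

Sections 2 and 3 contain the model and the results. Section 4 gives a variational formula and the lower bounds. In Section 5 we deduce the upper bound from two propositions on conserved densities. Section 6 defines quantum extrema of the height function, and Section 7 uses them to prove the two propositions. The Appendix contains two estimates on $q$-Clebsch–Gordan coefficients.

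## 2 The model

### 2.1 Notation

Let $X_x,Y_x,Z_x$ be the Pauli matrices at $x\in\mathbb Z$, and let $\sigma_x^\pm=(X_x\pm\mathrm iY_x)/2$. For a local observable $f$, we write $f_x$ for its translate, $\|f\|$ for its operator norm and $\tau(f)$ for its normalized trace. We set $\|f\|_2^2=\tau(f^*f)$. A *gradient* is an observable of the form $f_1-f$.

The form
$$\langle f,g\rangle_*=\sum_x\big(\tau(f_x^*g)-\tau(f^*)\tau(g)\big)$$
defines a Hilbert space $\mathcal H$ in which constants and gradients vanish. The non-trivial Pauli strings, modulo translations, form an orthonormal basis.

### 2.2 The XXZ chain with dephasing

Let
$$H_x=\sigma_x^+\sigma_{x+1}^-+\sigma_x^-\sigma_{x+1}^++\tfrac\Delta2Z_xZ_{x+1}.$$
The generator is $\mathcal L=A-\gamma S$, where
$$Af=\mathrm i\sum_x[H_x,f],\qquad Sf=\tfrac12\sum_x(f-Z_xfZ_x).$$
Up to the unit of time, this is the model of [5]. We have $\mathcal LZ_x=j_{x-1}-j_x$, with $j=X_0Y_1-Y_0X_1$. The operator $S$ multiplies a Pauli string by its number of letters $X$ and $Y$. Its Dirichlet form is
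$$\mathcal E(f)=\langle f,Sf\rangle_*=\tfrac14\Big\|\sum_x[Z_0,f_x]\Big\|_2^2.\tag{2.1}$$

Grade $\mathcal H$ by the length of strings. Only the two outer bonds can increase the length, and $A$ is antisymmetric. Hence $\mathcal L$ is a direct sum of dissipative matrices plus a bounded skew-adjoint operator. Its closure generates a contraction semigroup, and the local observables form a core.

### 2.3 The diffusion constant

For $\lambda>0$ define
$$D(\gamma,\lambda)=\int_0^\infty e^{-\lambda t}\langle j,e^{t\mathcal L}j\rangle_*\,dt=\langle j,(\lambda-\mathcal L)^{-1}j\rangle_*.$$
The Green–Kubo diffusion constant is $D(\gamma)=\lim_{\lambda\downarrow0}D(\gamma,\lambda)$.

Transposition is a unitary involution of $\mathcal H$ that commutes with $S$ and anticommutes with $A$. We call its eigenvectors *even* and *odd*. The current is odd, and $S\ge1$ on odd vectors.

On observables that conserve the magnetization, conjugation by $\prod_{x\text{ even}}Z_x$ followed by transposition replaces $\Delta$ by $-\Delta$ and preserves $S$ and $j$. In the proofs we may therefore assume
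$$\Delta=\tfrac12(q+q^{-1}),\qquad 0<q<1.$$

## 3 Main results

**Theorem 3.1.** *For every $\Delta_0>1$ there is $C<\infty$ such that, for all $|\Delta|\ge\Delta_0$ and $0<\gamma\le1$, the limit $D(\gamma)$ exists and*
$$0<D(\gamma)\le\frac{C}{|\Delta|\sqrt{\log(|\Delta|/\gamma)}}.$$

The next statement extends the known lower bound at $\gamma=0$ [11, 6, 15] to times of order $1/\gamma$, by the same method.

**Proposition 3.2.** *For every $|\Delta|>1$ there is $c>0$ such that $D(\gamma,\lambda)\ge c$ whenever $0<\lambda\le1$ and $0\le\gamma\le\lambda$.*

**Corollary 3.3 (Discontinuity).** *For every $|\Delta|>1$,*
$$\lim_{\gamma\downarrow0}D(\gamma)=0<\liminf_{\lambda\downarrow0}D(0,\lambda).$$

**Remark 3.4.** Theorem 3.1 confirms, as an upper bound, the factor $1/\Delta$ predicted in [5]. It also gives $\Delta D(\gamma)\to0$ as $\gamma/\Delta\to0$, which excludes the positive plateau predicted there. We do not claim that the logarithmic rate is optimal, and we do not treat Hamiltonian perturbations.

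## 4 Variational formula and lower bounds

Put $B=\lambda+\gamma S$ and
$$\Phi_\lambda(f)=\langle f,Bf\rangle_*+\langle j-Af,B^{-1}(j-Af)\rangle_*.$$

**Lemma 4.1.** *We have $D(\gamma,\lambda)=\inf\Phi_\lambda(f)$, the infimum being over even local $f$. For $\gamma>0$ the limit $D(\gamma)$ exists, and every local $f$ satisfies*
$$D(\gamma)\le\gamma\,\mathcal E(f)+\gamma^{-1}\|j-Af\|_*^2.\tag{4.1}$$

*Proof.* Choose local $\psi^n$ with $(B-A)\psi^n\to j$. Then $\langle\psi^n,B\psi^n\rangle_*$ and $\langle\psi^n,j\rangle_*$ both tend to $D(\gamma,\lambda)$. The even and odd parts of $\psi^n$ satisfy
$$B\psi_+^n-A\psi_-^n\to0,\qquad B\psi_-^n-A\psi_+^n\to j.$$
By the first relation, for even $f$,
$$\langle\psi^n,j\rangle_*=\langle\psi_-^n,j-Af\rangle_*-\langle B\psi_+^n,f\rangle_*+o(1).$$
The Cauchy–Schwarz inequality gives $D(\gamma,\lambda)\le\Phi_\lambda(f)$. By the second relation, $\Phi_\lambda(-\psi_+^n)\to D(\gamma,\lambda)$.

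Since $j-Af$ is odd, $\Phi_0(f)$ is finite. Moreover $\Phi_\lambda(f)\to\Phi_0(f)$ and $\Phi_\lambda\ge\frac\gamma{\gamma+\lambda}\Phi_0$. Hence $D(\gamma)=\inf\Phi_0$, which proves (4.1) for even $f$. Replacing a general $f$ by its even part does not increase the right side of (4.1). ∎

For odd local $g$, write $\langle g,j\rangle_*=\langle g,j-Af\rangle_*-\langle Ag,f\rangle_*$. The lemma then gives
$$|\langle g,j\rangle_*|^2\le D(\gamma,\lambda)\big(\langle g,Bg\rangle_*+\langle Ag,B^{-1}Ag\rangle_*\big).\tag{4.2}$$
The diagonal part of $Aj$ is a multiple of the gradient $Z_1-Z_0$, so $Aj$ is orthogonal to $\ker S$. Taking $g=j$ proves $D(\gamma)>0$.

*Proof of Proposition 3.2.* The energy current is
$$e=\mathrm i[H_{-1},H_0]=\tfrac\Delta2(Z_{-1}j_0+j_{-1}Z_1)-\tfrac12(X_{-1}Z_0Y_1-Y_{-1}Z_0X_1).$$
It is conserved [17]: $Ae=k_{-1}-k$ for a traceless local $k$. Let $\ell=\lceil1/\lambda\rceil$ and
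$$\varphi(y)=\min\{1,(2-|y|/\ell)_+\},\qquad g=\tfrac12\sum_y\varphi(y)\{Z_y,e\}.$$
Then $g$ is odd and $\langle g,j\rangle_*=2\Delta$. Up to a gradient,
$$Ag=\tfrac12\sum_y(\varphi(y+1)-\varphi(y))\big(\{j_y,e\}-\{Z_{y+1},k\}\big).$$
In both sums, two terms are orthogonal when their values of $|y|$ differ by more than a constant. Thus $\|g\|_*^2\le C\ell$ and $\|Ag\|_*^2\le C/\ell$, with $C$ depending on $\Delta$. Since $Sg=2g$, the bracket in (4.2) is bounded. ∎

## 5 Construction of the test function

### 5.1 Conserved densities

From now on, constants are uniform in $\Delta\ge\Delta_0$ and in all positions and levels. The scale $J$ runs over large powers of two. A family of observables $f$ indexed by $J$ is called

- *tame* if it is supported in $[-J^C,J^C]$ and $\|f\|\le J^C$;
- *admissible* if it is tame and $\|[Z_x,f]\|\le qJ^C$ for all $x$;
- *negligible* if it is tame and $\|f\|_2=O(J^{-K})$ for every $K$.

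Each class is stable under products of two factors and under sums of polynomially many terms. The product of a tame and a negligible observable is negligible. A tame $f$ satisfies $\|f\|_*\le J^C\|f\|_2$. If $f$ is admissible, then $\mathcal E(f)\le q^2J^C$, and $Af$ is tame because $\Delta q\le1$.

We write $f\approx g$ if $f-g$ is negligible, and $f\simeq g$ if this holds up to a gradient.

A *conserved density* is an admissible $\alpha$ together with a tame traceless current $j^\alpha$ such that $A\alpha\approx j^\alpha_{-1}-j^\alpha$. An example is $Z=Z_0$. For two conserved densities put
$$T_y(\alpha,\beta)=j^\alpha_y\,\beta-\alpha_{y+1}\,j^\beta.$$

The following two propositions are proved in Section 7.

**Proposition 5.1.** *For $J\ge J_0$ there are conserved densities $\mu^J$ with $\tau(\mu^J)=1$ and currents $v^J$, and admissible $w^J,\tilde w^J$, such that*
$$T_0(Z,\mu^J)\simeq Aw^J,\qquad T_0(\mu^J,\mu^{2J})\simeq A\tilde w^J.$$

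**Proposition 5.2.** *Let $\bar\mu$ be the average of $\mu^J$ over the $n$ scales $J=2^n,2^{n+1},\dots,2^{2n-1}$. For every $K$,*
$$\mathcal E(\bar\mu)\le Cq^2/n+O(2^{-Kn}).$$

### 5.2 Products of densities

The Leibniz rule gives $A(\alpha_y\beta)\simeq T_{y-1}-T_y$. For $\ell$ at most polynomial in $J$, it follows that
$$T_0(\alpha,\beta)\simeq AG_\ell(\alpha,\beta)+\bar T_\ell(\alpha,\beta),\tag{5.1}$$
where
$$G_\ell(\alpha,\beta)=\sum_{y=1}^\ell\Big(1-\frac y\ell\Big)\alpha_y\beta,\qquad \bar T_\ell=\frac1\ell\sum_{y=0}^{\ell-1}T_y.$$

**Lemma 5.3.** *Let $f,g$ be tame and traceless. Let $\varphi:\mathbb Z\to\mathbb R$ have finite support and total variation at most $4$. With constants independent of $\varphi$,*
$$\Big\|\sum_y\varphi(y)f_yg\Big\|_*\le2\|\varphi\|_{\ell^2}\|f\|_*\|g\|_*+J^C.$$
*If $g$ is admissible, then also*
$$\mathcal E\Big(\sum_y\varphi(y)Z_yg\Big)\le C\|\varphi\|_{\ell^2}^2\,\mathcal E(g)+q^2J^C.$$

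*Proof.* Let $f,g$ be supported in $[-R,R]$. The terms with $|y|\le10R$ are absorbed in the errors. For $y,y'>10R$, expansion in Pauli strings gives
$$\langle f_yg,f_{y'}g\rangle_*=\chi(y-y'),\qquad\chi(z)=\sum_x\tau(f_{x+z}^*f)\,\tau(g_x^*g).$$
The kernel $\chi$ vanishes for $|z|>4R$, and its sum is $\|f\|_*^2\|g\|_*^2$. By the bound on the total variation, replacing $\varphi(y')$ by $\varphi(y)$ in $\sum\varphi(y)\varphi(y')\chi(y-y')$ costs at most $J^C$. The range $y<-10R$ is treated in the same way.

For the second bound, use $S(Z_yg)=Z_ySg$ for $|y|>R$. The factor $\tau(g_x^*g)$ is then replaced by $\tau(g_x^*Sg)$, which is $O(q^2J^C)$ and sums to $\mathcal E(g)$. ∎

Put $m^J=\mu^J-1$. Proposition 5.1 and (5.1) give
$$j\simeq A\big(w^J-G_\ell(Z,m^J)\big)-\bar T_\ell(Z,m^J),\tag{5.2}$$
$$v^J-v^{2J}\simeq A\big(\tilde w^J-G_\ell(m^J,m^{2J})\big)-\bar T_\ell(m^J,m^{2J}).\tag{5.3}$$

**Lemma 5.4.** *For each $K$ there is an admissible $g$ with $\|j-Ag\|_*=O(J^{-K})$. There is an admissible $g^J$ with $\|v^J-Ag^J\|_*\le C$.*

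*Proof.* By Lemma 5.3, the last terms of (5.2) and (5.3) have norm at most $J^C\ell^{-1/2}$, with $C$ independent of $\ell$. Take for $\ell$ a large power of $J$. This proves the first claim. It also shows that $v^J-v^{2J}$ is within $C/J$ of the image under $A$ of an admissible observable. Summing over the dyadic scales from $J_0$ to $J/2$ proves the second claim. ∎

### 5.3 Conclusion of the proof of Theorem 3.1

Let $R=2^n$. Let $m,v,w$ be the averages of $m^J,v^J,w^J$ over the scales in Proposition 5.2. We now use the conventions of Section 5.1 at scale $R$. By linearity, (5.2) holds for $m,v,w$.

By Lemma 5.4 there are traceless admissible $g,g'$ such that $r=j-Ag$ and $r'=v-Ag'$ satisfy
$$\|r\|_*\|m\|_*\le C,\qquad\|r'\|_*\le C.$$
Put $G'=\ell^{-1}\sum_{y=0}^{\ell-1}(g_ym-Z_{y+1}g')$. The Leibniz rule and the two continuity equations give
$$\bar T_\ell(Z,m)\simeq AG'+\frac1\ell\sum_{y=0}^{\ell-1}(r_ym-Z_{y+1}r')+\frac1\ell\big((g-g_\ell)v+(j-j_\ell)g'\big).$$

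Our test function is
$$f=w-G_\ell(Z,m)-G'.$$
By (2.1), the Dirichlet form of each summand $g_ym-Z_{y+1}g'$ is at most $q^2R^C$, uniformly in $y$. Lemma 5.3 and Proposition 5.2 therefore yield
$$\|j-Af\|_*\le C\ell^{-1/2}+R^{C_1}/\ell+O(R^{-K}),$$
$$\mathcal E(f)\le Cq^2\big(\ell/n+R^{C_1}\big)+O(R^{-K}).$$
These bounds hold for every $K$, provided $\ell$ is bounded by a fixed power of $R$. The exponent $C_1$ does not depend on that power.

If $\Delta/\gamma$ is bounded, the theorem follows from (4.1) with $f=0$. Otherwise choose
$$n=\Big\lfloor\frac{\log_2(\Delta/\gamma)}{4C_1}\Big\rfloor,\qquad\ell=\Big\lceil\frac{\Delta\sqrt n}\gamma\Big\rceil.$$
Then $R^{2C_1}\le\ell/n$, and $\ell$, $1/q$ and $1/\gamma$ are bounded by a fixed power of $R$. By (4.1),
$$D(\gamma)\le C\Big(\frac{\gamma q^2\ell}n+\frac1{\gamma\ell}\Big)\le\frac C{\Delta\sqrt n}.\qquad∎$$

## 6 Extrema of the height from symmetries

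### 6.1 The quantum minimum

We work on an open chain, of length polynomial in $J$, that contains all relevant sites in its interior. The *height* is $h(x)=\sum_{y\le x}Z_y$, and $Ah(x)=-j_x$. Basis vectors are paths $|h\rangle$, and under $\tau$ the path is a simple random walk.

For $a\le b$ let
$$F_{ab}=(1-q^2)\sum_{y=a+1}^bq^{h(y-1)}\sigma_y^-.$$
We use the following standard facts [12]. Up to a function of $h(a)$ and $h(b)$, the operator $F_{ab}$ is the lowering operator of the $*$-representation of $U_q(\mathfrak{sl}_2)$ on the sites $a+1,\dots,b$. This representation is an orthogonal sum of irreducible ones, and the Clebsch–Gordan rule is that of $\mathfrak{sl}_2$. Let $N_{ab}$ be the operator equal to $N$ on the components of dimension $N+1$, and put
$$M_{ab}=\tfrac12\big(h(a)+h(b)-N_{ab}\big).$$
This operator is integer valued, and $M_{ab}\le\min(h(a),h(b))$. The usual matrix elements of the lowering operator read
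$$F_{ab}^*F_{ab}=q^{2M_{ab}}\big(1-q^{2(h(b)-M_{ab})}\big)\big(1-q^{2(h(a)-M_{ab}+1)}\big).\tag{6.1}$$
With $\kappa=(q^{-1}-q)/4$, the symmetry of the Hamiltonian gives
$$[H_x-\kappa(Z_x-Z_{x+1}),M_{ab}]=0,\qquad a<x<b.\tag{6.2}$$
Reversing the paths on $[a,b]$ exchanges the raising and lowering operators, so it preserves $M_{ab}$.

We regard $M_{ab}$ as a quantum version of $\min_{[a,b]}h$. The two agree when $b-a\le1$. For $u\in\mathbb Z$ define
$$Q^u_{ab}=\mathbf 1\{M_{ab}>u\}.$$
Let $P^u_{ab}$ be the image of $Q^{-u}_{ab}$ under the global spin flip. These real symmetric projections correspond to the events that the path stays above $u$ and below $u$, respectively.

### 6.2 Localization in height

**Definition 6.1.** An operator $O$ is *banded* if, for all $x,s,s'$,
$$\|\mathbf 1_{h(x)=s}\,O\,\mathbf 1_{h(x)=s'}\|\le Ce^{-c|s-s'|}.$$
A banded operator is *confined to $I\subset\mathbb Z$ at $x$* if $\|O\mathbf 1_{h(x)=s}\|\le Ce^{-c\operatorname{dist}(s,I)}$ for all $s$.

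Summing geometric series gives the following rules, with new constants.

- Banded operators have norm at most $C$.
- A product of banded operators is banded, and it inherits every confinement of each factor.
- Confinement at $x$ implies confinement at $x\pm1$.
- An operator confined at $x$ to each of two levels at distance at least $J$ has norm $O(e^{-cJ})$.

**Proposition 6.2.** *Write $Q=Q^u$ and $Q^{(x)}_{ab}=q^{-1}[Z_x,Q_{ab}]$.*

1. *$Q_{ab}$ and $Q_{ab}^{(x)}$ are banded, and confined to $(u,\infty)$ at every point of $[a,b]$.*
2. *$Q_{a,b-1}-Q_{ab}$ is confined to $u$ at $b$, and $Q_{a+1,b}-Q_{ab}$ is confined to $u$ at $a$.*
3. *$Q^{(x)}_{ab}$ is confined to $u$ at $x$.*
4. *For $a<b$ we have $AQ_{ab}=Q^L_{ab}+Q^R_{ab}$, where both terms are odd and satisfy 1. They are confined to $u$ at $a$ and at $b$, respectively.*

*The same statements hold for $P^u$, with $(-\infty,u)$ in 1.*

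*Proof.* **1.** For $a<x<b$ put $E=Q_{ab}-Q_{ax}Q_{xb}$. Fix irreducible components on $(a,x]$ and on $(x,b]$, the spins outside $(a,b]$, and $h(b)$. We call the resulting subspace a *block*. It has an orthonormal basis $e_k$ of eigenvectors of $h(x)$, labelled by $k=\min(M_{ax},M_{xb})$. On a block, $h(x)-2k$ is constant, $k\le h(x)$, and $Q_{ax}Q_{xb}=\mathbf 1_{k>u}$. Lemma 8.1 gives
$$|\langle e_k,Ee_{k'}\rangle|\le Cq\,e^{-c(|k-u|+|k'-u|)}.\tag{6.3}$$
This proves both properties of $Q_{ab}$ at $x$. It does so with an extra factor $q$ when $s\ne s'$ in the first bound of Definition 6.1, and when $s\le u$ in the second. For $x\notin(a,b)$, the operator $Q_{ab}$ commutes with $h(x)$, and it vanishes where $h(a)\le u$ or $h(b)\le u$.

Applying (6.3) twice gives $Q_{ab}=Q_{a,x-1}Q_{x-1,x}Q_{xb}+O(q)$. The product commutes with $Z_x$, so $\|Q^{(x)}_{ab}\|\le C$. Together with the extra factors $q$, this proves 1 for $Q_{ab}^{(x)}$.

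**2.** Let $k_0=\frac12(h(a)+h(b)-1-N_{a,b-1})$. By Lemma 8.2,
$$Q_{ab}-Q_{a,b-1}=(M_{ab}-M_{a,b-1})\mathbf 1_{k_0=u}.$$
By the same lemma, its norm on $\{h(b)=s\}$ is at most $q^{s-u}\mathbf 1_{s\ge u}$. The statement at $a$ follows by reversal.

**3.** We may assume $a<x\le b$, since otherwise the commutator vanishes. By 1 it suffices to treat $h(x)=s>u$. Fix $h(a)$, $h(b)$, $N_{a,x-1}$ and $N_{xb}$, which commute with all operators involved. The numbers $h(a)-N_{a,x-1}$ and $h(b)-N_{xb}$ have opposite parity. By reversal we may assume that the first is smaller. Since $N_{ax}\ge N_{a,x-1}-1$, we then have $M_{ax}\le M_{xb}$, and so $Q_{ab}=Q_{ax}+E$.

Put $W=M_{ax}-M_{a,x-1}$. The operator $Z_x-2W=N_{ax}-N_{a,x-1}$ commutes with $E$. Hence
$$[Z_x,Q_{ab}]=[Z_x,Q_{ax}-Q_{a,x-1}]+2[W,E].$$
By the proof of 2, the first term has norm at most $2q^{s-u}$ on $\{h(x)=s\}$.

For the second term let $k(s)=\frac12(h(a)+s-1-N_{a,x-1})$. The operator $W$ commutes with $h(x)$. Lemma 8.2 and (6.3) give
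$$\|W\mathbf 1_{h(x)=s}\|\le q^{|s-k(s)|},\qquad\|\mathbf 1_{h(x)=s'}E\mathbf 1_{h(x)=s}\|\le Cq\,e^{-c(|k(s)-u|+|k(s')-u|)}.$$
Since $s-s'=2(k(s)-k(s'))$, summing over $s'$ bounds both $EW$ and $WE$ on $\{h(x)=s\}$ by $Cq\,e^{-c|s-u|}$.

**4.** By (6.2) we may take
$$Q^L_{ab}=\mathrm i[H_a+\kappa Z_{a+1},Q_{ab}],\qquad Q^R_{ab}=\mathrm i[H_b-\kappa Z_b,Q_{ab}].$$
The hopping part of $H_b$ is banded and commutes with $Q_{a,b-1}$, so its contribution is controlled by 1 and 2. The rest of $Q^R_{ab}$ is $\mathrm iq(\frac\Delta2Z_{b+1}-\kappa)Q^{(b)}_{ab}$, which is controlled by 1 and 3. The term $Q^L_{ab}$ is treated in the same way. Finally, $A$ commutes with the spin flip, which gives the statements for $P^u$. ∎

## 7 Proofs for the upcrossing densities

Fix $J$, and write $Q=Q^u$ and $P=P^{u+J}$. For $a<b$ put
$$\delta P_{ab}=P_{a,b-1}-P_{ab},\qquad\delta Q_{ab}=Q_{a+1,b}-Q_{ab},$$
$$U_{ab}=\delta P_{ab}\,\delta Q_{ab},\qquad V_{ab}=P^R_{ab}\,\delta Q_{ab},\qquad V'_{ab}=\delta P_{ab}\,Q^L_{ab}.$$
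With classical indicators in place of $P$ and $Q$, the operator $U_{ab}$ would indicate that $[a,b]$ is an upcrossing from $u$ to $u+J$.

### 7.1 Proof of Proposition 5.1

**Continuity equation.** Expand $AU_{ab}$ by Proposition 6.2(4). The terms containing $P^L$ are confined at $a$ to both $u$ and $u+J$, so they are negligible. The same holds at $b$ for the terms containing $Q^R$. Thus
$$AU_{ab}\approx(P^R_{a,b-1}-P^R_{ab})\,\delta Q_{ab}+\delta P_{ab}\,(Q^L_{a+1,b}-Q^L_{ab}).$$
Now $\delta Q_{ab}-\delta Q_{a,b-1}$ is confined to $u$ at $b$, and $\delta P_{ab}-\delta P_{a+1,b}$ is confined to $u+J$ at $a$. Therefore
$$AU_{ab}\approx V_{a,b-1}-V_{ab}+V'_{a+1,b}-V'_{ab}.\tag{7.1}$$

The operators $U,V,V'$ are confined to $u$ at $a$ and to $u+J$ at $b$, so they are negligible for $b-a<J/2$. By Proposition 6.2(1), they are $O(e^{-cJ})$ on every path that leaves $[u-J,u+2J]$ inside $(a,b)$. A random walk stays in this strip for $J^3-2$ steps with probability $O(e^{-cJ})$. Hence they are also negligible for $b-a\ge J^3$. We redefine them to be zero unless $J/2\le b-a\le J^3$. Then (7.1) holds for all $a,b$.

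Set
$$\rho^u_b=\sum_aU_{ab},\qquad\eta^u_b=\sum_aV_{ab},\qquad\rho_b=\sum_u\rho^u_b,\qquad\eta_b=\sum_u\eta^u_b.$$
Only polynomially many levels contribute. A sum over all levels is unchanged when a constant is added to $h$. Hence $\rho_b$ and $\eta_b$ are translates of local observables $\rho$ and $\eta$ that do not depend on the ambient chain. The same applies to the other sums over levels below.

Summing (7.1) over $a$ gives $A\rho_b^u\approx\eta^u_{b-1}-\eta^u_b$. The observable $\rho$ is admissible by Proposition 6.2(1). Also $\tau(\eta)=0$, because $P^R$ is odd and $\delta Q$ is even. So $\rho$ is a conserved density with current $\eta$.

**The first identity.** Since $Ah(0)=-j$ and $h(0)=h(-1)+Z_0$,
$$A\sum_u(h(0)-u)\rho_0^u\approx-j\rho+\sum_u(h(0)-u)(\eta^u_{-1}-\eta^u_0)\simeq-j\rho+Z_1\eta=-T_0(Z,\rho).$$

**The second identity.** We use tildes for the objects at scale $2J$ and level $u'$. Let $\tilde W_x^{u'}=\sum_{a\le x<b}\tilde U_{ab}$. Then
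$$A\tilde W_0^{u'}\approx\tilde\eta_0^{u'}+\sum_b\tilde V'_{1b},\qquad\tilde W_1^{u'}-\tilde W_0^{u'}=\sum_b\tilde U_{1b}-\tilde\rho_1^{u'}.$$
The summands over $b$ are confined to $u'$ at $1$. The summands of $\rho_0^u$ and $\eta_0^u$ are confined to $u+J$ at $0$. For $u>u'$ their products are therefore negligible, and
$$A\sum_{0<u-u'<2J}\rho_0^u\tilde W_0^{u'}\simeq\sum_{0<u-u'<2J}\big(\rho_0^u\tilde\eta_0^{u'}-\eta_0^u\tilde\rho_1^{u'}\big).$$
For all other pairs, the levels $u+J$ and $u'+2J$ are at distance at least $J$, so the summand on the right is negligible. The right side is thus $\simeq-T_{-1}(\rho,\tilde\rho)$. Finally, $T_0(\rho,\tilde\rho)\simeq T_{-1}(\rho,\tilde\rho)-A(\rho\tilde\rho)$.

All the observables to which $A$ has been applied are admissible. By Lemma 7.2 below, we may take $\mu^J=\rho/\tau(\rho)$ and $v^J=\eta/\tau(\rho)$. ∎

### 7.2 Decomposition into cells

Let $\Lambda=J^{10}$, and let $\mathcal U^u=\sum_{-\Lambda\le a<b\le\Lambda}U_{ab}$, without the truncation in $b-a$. Since $U_{ab}$ commutes with $h(a)$ and is confined to $u$ at $a$, we have $\|\sum_uU_{ab}\|\le C$. Hence
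$$\sum_u\mathcal U^u\approx\sum_{|x|\le\Lambda}\rho_x+\partial,\tag{7.2}$$
where the boundary term $\partial$ has norm $O(J^6)$ and commutes with $Z_0$.

Given a path $h$, let $t_0<0<t_1$ be the points nearest to $0$ at which $|h-h(0)|=J/8$. Continue in both directions, marking a new point $t_i$ whenever the path has moved by $J/8$ from the previous mark. The marks cut $[-\Lambda,\Lambda]$ into *cells* $I_i=[t_i,t_{i+1}]$, the outer two being truncated. On each cell, $h$ oscillates by at most $J/4$. For $i<k$ define
$$\Gamma_{ik}=(P_{t_{i+1},t_k}-P_{t_{i+1},t_{k+1}})(Q_{t_{i+1},t_k}-Q_{t_i,t_k}).$$
Call the pair $i<k$ *short* if the values $h(t_{i+1}),\dots,h(t_k)$ lie within $3J$ of each other.

**Lemma 7.1.** *Uniformly in $h$ and $u$,*
$$\mathcal U^u|h\rangle=\sum_{i<k\text{ short}}\Gamma_{ik}|h\rangle+O(e^{-cJ}).$$
*The same holds with classical indicators in place of $P$ and $Q$.*

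*Proof.* Let $a\in[t_i,t_{i+1})$ and $b\in(t_k,t_{k+1}]$. The vector $U_{ab}|h\rangle$ is exponentially small unless
$$|h(a)-u|\le J/4\quad\text{and}\quad|h(b)-u-J|\le J/4.$$
These conditions exclude $i=k$. For $i<k$, the vector $\delta P_{t_{i+1},b}\,\delta Q_{a,t_k}|h\rangle$ is also exponentially small unless they hold.

Suppose they hold. Then $h\le u+J/2$ on $I_i$ and $h\ge u+J/2$ on $I_k$. Move the left endpoint of $P$ from $a$ to $t_{i+1}$, and the right endpoint of $Q$ from $b$ to $t_k$, one site at a time. By Proposition 6.2(2), each step costs $O(e^{-cJ})$.

In all cases we may thus replace $U_{ab}$ by $\delta P_{t_{i+1},b}\,\delta Q_{a,t_k}$. The sum over $a$ and $b$ telescopes to $\Gamma_{ik}$. If the pair is not short, then $h$ leaves $[u-J,u+2J]$ in $[t_{i+1},t_k]$, and $\Gamma_{ik}|h\rangle$ is exponentially small by Proposition 6.2(1). The classical indicators have the same confinement properties. ∎

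**Lemma 7.2.** *We have $\tau(\rho)=\frac1{2J}+O(J^{-3/2})$.*

*Proof.* Proposition 6.2(1), and a telescoping sum of the terms in Proposition 6.2(2), give
$$\big\|\big(Q_{ab}-\mathbf 1\{\min\nolimits_{[a,b]}h>u\}\big)|h\rangle\big\|\le J^Ce^{-c|\min_{[a,b]}h-u|}.$$
A similar bound holds for $P$. For a fixed short pair, $\Gamma_{ik}|h\rangle$ is therefore within $O(e^{-c\sqrt J})$ of its classical version, except at $O(\sqrt J)$ levels $u$. At these levels the difference is bounded.

Each untruncated cell has length at least $cJ^2$ with probability at least $1/2$, independently of the others. The expected number of cells is thus $O(\Lambda/J^2)$. Given the lengths, the increments of $h$ over the cells $I_i$, $i\ne0$, are independent and uniform on $\{\pm J/8\}$. So the expected number of short pairs is also $O(\Lambda/J^2)$.

By (7.2), $\tau(\rho)$ differs from its classical version by $O(J^{-3/2})$. Up to a negligible error, the latter is the probability that a walk steps down and then descends to depth $J$ before returning to its starting level. This probability is $1/(2J)$. ∎

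### 7.3 Proof of Proposition 5.2

Since $|h\rangle$ is an eigenvector of $Z_0$, Lemma 7.1 gives
$$[Z_0,\mathcal U^u]|h\rangle=\sum_{\substack{i<k\text{ short}\\ i\le0\le k}}[Z_0,\Gamma_{ik}]|h\rangle+O(e^{-cJ}).$$
We may discard the event that $I_0$ is truncated, since its probability is $O(e^{-cJ})$. For the two-sided infinite walk, let $\nu$ be the number of short pairs with $i\le0\le k$, and put
$$d_-=h(0)-\min_{I_0}h,\qquad d_+=\max_{I_0}h-h(0).$$

Each $q^{-1}[Z_0,\Gamma_{ik}]$ is a signed sum of at most eight products $PQ^{(0)}$ or $P^{(0)}Q$. The factor carrying the commutator vanishes unless its interval contains $I_0$. By Proposition 6.2(1) and (3),
$$\|PQ^{(0)}|h\rangle\|\le Ce^{-c\max\{|h(0)-u|,\;u-h(0)+d_-\}}\le Ce^{-c'(|h(0)-u|+d_-)}.$$
The same bound holds for $P^{(0)}Q$, with $u+J$ and $d_+$. Summing over $u$ and using (7.2) and Lemma 7.2, we obtain
$$\Big\|\sum_x[Z_0,\mu_x^J]\,|h\rangle\Big\|\le CqJ\,\Xi_J(h)+\varepsilon_J(h),\qquad\Xi_J=\nu\,(e^{-cd_-}+e^{-cd_+}),\tag{7.3}$$
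where $\mathbb E\,\varepsilon_J^2=O(J^{-K})$ for every $K$.

The number $\nu$ is at most $(1+\nu_-)(1+\nu_+)$. Here $\nu_+$ counts the $k\ge1$ for which $h(t_1),\dots,h(t_k)$ lie within $3J$ of each other, and $\nu_-$ is its analogue on the left. The variables $\nu_\pm$ have exponential tails uniformly in $J$. By the strong Markov property they are independent of $d_\pm$.

For $1\le s\le J/8$, the event $d_-<s$ requires the walk to reach $h(0)+J/8$ before $h(0)-s$ on both sides of the origin. Hence $\mathbb P(d_-<s)\le(8s/J)^2$. This bound is trivial for larger $s$, and it also holds for $d_+$. It follows that
$$\mathbb E\,\Xi_J^p\le C_pJ^{-2}\qquad\text{for all }p\ge1.$$
For $J\le J'$, Hölder's inequality with exponents $3$ and $3/2$ now gives
$$JJ'\,\mathbb E[\Xi_J\Xi_{J'}]\le CJJ'\,J^{-2/3}(J')^{-4/3}=C(J/J')^{1/3}.$$
The sum of these terms over all pairs among $n$ dyadic scales is $O(n)$. Together with (2.1) and (7.3), this proves the proposition. ∎

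## 8 Appendix

### 8.1 Splitting an interval

**Lemma 8.1.** *In a block, let $\psi_l$ be the unit eigenvector of $M_{ab}$ with eigenvalue $l$. Then*
$$|\langle e_k,\psi_l\rangle|\le C(1+|k-l|)\,q^{|k-l|},$$
*and (6.3) holds.*

*Proof.* The eigenvalues are simple by the Clebsch–Gordan rule. Write $F=F_{ab}=F_{ax}+F_{xb}$.

Let $k>l$. Then $l<h(b)$, so (6.1) gives $\|F\psi_l\|\ge(1-q^2)q^l$ and $\|Fe_k\|\le2q^k$. Since $\psi_l$ is an eigenvector of $F^*F$, we have $|\langle e_k,\psi_l\rangle|\,\|F\psi_l\|\le\|Fe_k\|$. This proves the bound.

Let $k<l$. Put $\phi_k=q^k|\langle e_k,\psi_l\rangle|$, with $\phi_k=0$ outside the block. Write
$$\|F_{ax}e_k\|=q^{M_{ax}}\alpha_k,\qquad\|F_{xb}e_k\|=q^{M_{xb}}\beta_k.$$
By (6.1), $\alpha_k,\beta_k\le1$. Any product of non-zero $\alpha_k$ with distinct indices is at least $\prod_{i\ge1}(1-q^{2i})$, and the same holds for the $\beta_k$.

The vectors $F_{ax}e_k$ and $F_{xb}e_{k-1}$ are multiples of one unit vector, and these unit vectors are orthogonal for different $k$. Moreover $\|F\psi_l\|\le q^l$. The difference $M_{ax}-M_{xb}$ is constant on the block, so there are two cases.

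- If $M_{ax}<M_{xb}$, then no $\alpha_k$ vanishes, and $\alpha_k\phi_k\le q^l+q\phi_{k-1}$. Iterating from the smallest index gives $\phi_k\le Cq^l$.
- If $M_{ax}\ge M_{xb}$, then $\beta_k\neq0$ for $k<l\le h(b)$, and $\beta_k\phi_k\le q^l+\phi_{k+1}$. Iterating downwards from $\phi_l\le q^l$ gives $\phi_k\le C(1+l-k)q^l$.

This proves the first claim.

The entry $\langle e_k,Ee_{k'}\rangle$ is $\pm\sum_l\langle e_k,\psi_l\rangle\langle\psi_l,e_{k'}\rangle$. The sum is over $l\le u$ if $k,k'>u$, and over $l>u$ otherwise. In each case it is at most $Cd^3q^d$, where $d=|k-u-\frac12|+|k'-u-\frac12|\ge1$. This gives (6.3). ∎

### 8.2 Adding one site

**Lemma 8.2.** *Fix $h(a)$, $h(b)$ and $N_{a,b-1}$, and put $k=\frac12(h(a)+h(b)-1-N_{a,b-1})$. Then $k\le h(b)$, the operators $M_{ab}$ and $M_{a,b-1}$ take values in $\{k,k+1\}$, and*
$$\|M_{ab}-M_{a,b-1}\|\le q^{h(b)-k}.$$

*Proof.* The possible values follow from $h(b-1)=h(b)\pm1$ and $N_{ab}=N_{a,b-1}\pm1$. Put $r=h(a)-k$, $s=h(b)-k$ and $t=q^2$. Then $r,s\ge0$. If $s=0$ the bound is trivial, and if $r=0$ both operators equal $k$.

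Otherwise each block is two-dimensional, and its vector $e_k$ has $Z_b=1$. By (6.1),
$$\|F_{ab}e_k\|^2=t^k(1-t^{s-1})(1-t^{r+1})+t^{k+s-1}(1-t)^2.$$
With $p=|\langle e_k,\psi_{k+1}\rangle|^2$, the same quantity equals
$$(1-p)\,t^k(1-t^s)(1-t^{r+1})+p\,t^{k+1}(1-t^{s-1})(1-t^r).$$
Solving gives $p=t^s(1-t^r)/(1-t^{r+s})\le q^{2s}$. The operators $M_{ab}-k$ and $M_{a,b-1}-k$ are rank-one projections whose difference has norm $\sqrt p$. ∎

## References

1. C. Bernardin, F. Huveneers, *Small perturbation of a disordered harmonic chain by a noise and an anharmonic potential*, arXiv:1111.6383.
2. C. Bernardin, S. Olla, *Transport properties of a chain of anharmonic oscillators with random flip of velocities*, J. Stat. Phys. 145 (2011).
3. P. Biane, P. Bougerol, N. O'Connell, *Littelmann paths and Brownian paths*, Duke Math. J. 130 (2005).
4. J. De Nardis, D. Bernard, B. Doyon, *Diffusion in generalized hydrodynamics and quasiparticle scattering*, SciPost Phys. 6, 049 (2019).
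5. J. De Nardis, S. Gopalakrishnan, R. Vasseur, B. Ware, *Subdiffusive hydrodynamics of nearly integrable anisotropic spin chains*, Proc. Natl. Acad. Sci. USA 119 (2022), arXiv:2109.13251.
6. B. Doyon, *Diffusion and superdiffusion from hydrodynamic projections*, J. Stat. Phys. 186, 25 (2022).
7. S. Gopalakrishnan, R. Vasseur, *Kinetic theory of spin diffusion and superdiffusion in XXZ spin chains*, Phys. Rev. Lett. 122, 127202 (2019).
8. S. Gopalakrishnan, R. Vasseur, *Long-lived local coherences at high temperature from frozen domain walls*, arXiv:2610.20724.
9. M. Kraft, M. Kempa, J. Wang, S. Nandy, R. Steinigeweg, *Scaling of diffusion constants in perturbed easy-axis Heisenberg spin chains*, arXiv:2410.22586.
10. L. Levine, H. Lyu, J. Pike, *Double jump phase transition in a soliton cellular automaton*, arXiv:1706.05621.
11. M. Medenjak, C. Karrasch, T. Prosen, *Lower bounding diffusion constant by the curvature of Drude weight*, Phys. Rev. Lett. 119, 080602 (2017).
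12. V. Pasquier, H. Saleur, *Common structures between finite systems and conformal field theories through quantum groups*, Nucl. Phys. B 330 (1990).
13. P. Prelovšek, S. Nandy, Z. Lenarčič, M. Mierzejewski, J. Herbrych, *From dissipationless to normal diffusion in the easy-axis Heisenberg spin chain*, Phys. Rev. B 106, 245104 (2022).
14. T. Prosen, *Lower bounds on high-temperature diffusion constants from quadratically extensive almost-conserved operators*, Phys. Rev. E 89, 012142 (2014).
15. K. Takasan, *Microscopic proof of spin transport and crossover exponents in the XXZ chain at infinite temperature*, arXiv:2612.51189.
16. A. B. Zamolodchikov, *Expectation value of composite field $T\bar T$ in two-dimensional quantum field theory*, arXiv:hep-th/0401146.
17. X. Zotos, F. Naef, P. Prelovšek, *Transport and conservation laws*, Phys. Rev. B 55, 11029 (1997).
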